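# Bifurcations and Galois Groups of Periodic Points in Families of Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the family $z^d+c$, analytic continuation realizes every permutation of the points of period $n$ that commutes with the dynamics. We prove that this holds for all large $n$ in the family $f(z)+c$, where $f$ is an arbitrary complex polynomial of degree at least two.

More generally, we treat all algebraic one-parameter families of polynomials that are non-degenerate at infinity and have no rotational symmetry. Their dynatomic polynomials are irreducible for large $n$. The Galois groups have bounded index in the maximal group, and they are maximal outside of finitely many geometric progressions of periods. Such exceptional progressions do occur.

**Contents.** 1. Introduction. 2. Background. 3. Galois Groups of Regular Families. 4. Symbolic Dynamics at the Punctures. 5. The Geometry of Typical Parameters. 6. Counting Branch Points. 7. Parabolic Parameters and Permutations.

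## 1. Introduction

Loops in a parameter space of polynomials permute the periodic points of each period. For $z^2+c$, the only restriction on these permutations is that they commute with the dynamics. The proof in [Sch] uses the combinatorics of the Mandelbrot set and the fact that, with a single critical orbit, all bifurcations are non-degenerate and happen one at a time. These tools are not available on a general curve in the space of polynomials.

We extend the theorem, for large periods, to $f(z)+c$ with $f$ arbitrary. Up to bounded index, we extend it to all curves without symmetry that avoid a certain set of codimension two at infinity (Section 3).

The proof compares two estimates for the number of branch points of a periodic point, viewed as an algebraic function. Symbolic dynamics at infinity gives an upper bound, which improves if the Galois orbit is small (Section 4). Passages near critical points force branching, and this gives a lower bound (Sections 5 and 6). The bounds are compatible only if the Galois group is highly transitive. Loops around parabolic parameters then determine the group (Section 7).

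The quadratic case is due to Bousch [Bo]. The family $z^d+c$ was treated by Lau and Schleicher [LS] and by Morton [Mo1, Mo2]; see also [BT, GO]. Morton's theorems apply to further weighted homogeneous families, but they assume for the given period that the polynomial defining the parabolic parameters has simple roots. We need no such transversality hypothesis. For general families, Ji and Xie [JX2] recently showed that bifurcations force the genus of dynatomic curves to grow faster than their degree. Our lower bound is a sharp form of this phenomenon in our class of families.

## 2. Background

Let $B$ be a smooth irreducible affine curve over $\mathbb C$, with function field $F$. The points added in its smooth compactification are its *punctures*. We consider families
$$p_c(z)=z^d+u_2(c)z^{d-2}+\dots+u_d(c),\qquad d\ge2,\quad u_i\in\mathcal O(B),$$
and write $p^n$ for the $n$-th iterate. Periodic points of $p$ are elements of $\overline F$; their *degrees* and *conjugates* are taken over $F$.

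Define the dynatomic polynomials by $p^n(z)-z=\prod_{k\mid n}P_k$. In our families, the roots of $P_n$ are simple and form $N_n$ orbits of exact period $n$. The Galois group $G_n$ of $P_n$ over $F$ is the group of permutations induced by analytic continuation. It lies in the group
$$W_n=(\mathbb Z_n)^{N_n}\rtimes S_{N_n}$$
of all permutations commuting with $p$, where $\mathbb Z_n=\mathbb Z/n\mathbb Z$.

Choose a point $z_O$ on each orbit $O$. For $\pi\in W_n$, write $\pi(z_O)=p^{k_O}(z_{\pi O})$ and set $\operatorname{rot}\pi=\sum k_O\in\mathbb Z_n$. This homomorphism does not depend on the choices. Let $W_n'$ consist of the elements of its kernel that permute the orbits evenly.

If $N_n\ge5$, every normal subgroup of $W_n$ that moves some orbit contains $W_n'$. Indeed, it induces all even permutations of orbits. Its commutators with $(\mathbb Z_n)^{N_n}$ therefore generate the vectors of sum zero, and the claim is clear in the quotient $\mathbb Z_n\times S_{N_n}$.

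We recall some potential theory; see [DS, DF]. Let $K_c$ be the filled Julia set, $g_c$ its Green function and $\mu_c=dd^cg_c$ its equilibrium measure. The function $g_c(z)$ is locally Hölder continuous in $(c,z)$. The capacity of $K_c$ is $1$, and $p_c$ multiplies $\mu_c$ by $d$ wherever it is injective.

For a critical point $\omega\in\mathcal O(B)$, let $e_\omega$ be its generic local degree, and put
$$\omega_j(c)=p_c^j(\omega(c)),\qquad g_\omega(c)=g_c(\omega(c)),\qquad \beta_\omega=dd^cg_\omega .$$
The support $S_\omega$ of $\beta_\omega$ is the boundary of $\{g_\omega=0\}$; it is nowhere dense and has no isolated points. In our families it is compact. Since $g_\omega$ is Hölder, any family of subharmonic functions $w$ that is relatively compact in $L^1_{\rm loc}(B)$ satisfies
$$\beta_\omega\{w\le-\tau\}\le Ce^{-\tau/C}\qquad(\tau\ge0),\tag{1}$$
and convergence in $L^1_{\rm loc}$ within such a family implies convergence in $L^1(\beta_\omega)$. We write $S=\bigcup_\omega S_\omega$ for the bifurcation locus. General facts on periodic points are in [Mi].

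## 3. Galois Groups of Regular Families

**3.1 Definition (Regular and Symmetric Families).**
The family $p$ is *regular* if at each puncture there is a Puiseux series $R$ with a pole such that $R^{-d}p_c(Rz)$ converges to a polynomial $\bar p$ with $d$ distinct roots. It is *symmetric* if $p_c(\xi z)=\xi p_c(z)$ identically for some root of unity $\xi\ne1$.

Regularity says that the curve approaches the divisor at infinity of weighted projective space away from the discriminant locus. After affine normalization, every family $f(z)+c$ is regular, with $c=-R^d$ and $\bar p=z^d-1$, and it is not symmetric.

**3.2 Theorem (Galois Groups of Regular Families).**
*Let $p$ be regular and not symmetric. There is a constant $C$ such that for all $n>C$:*

1. *$P_n$ is irreducible over $F$, and $G_n$ contains the kernel of $\operatorname{rot}$; in particular, $G_n$ induces all permutations of the orbits of period $n$;*
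2. *the index of $G_n$ in $W_n$ is at most $C$;*
3. *$G_n=W_n$, except possibly if $n=mq^a$ with $q$ prime and $m,q\le C$.*

**3.3 Theorem (Galois Groups for $f(z)+c$).**
*For every $f\in\mathbb C[z]$ of degree at least two, the family $f(z)+c$ has $G_n=W_n$ for all sufficiently large $n$.*

**Remark.** Small periods must be excluded: for $f=z^d+z$, the group $G_1$ is cyclic. Symmetric families must be excluded too: if $\xi$ has order $q$, the equation $p^{n/q}(z)=\xi z$ splits off a factor of $P_n$ for all large multiples $n$ of $q$. At the end of Section 7 we show that the exceptions in 3.2(3) occur.

The proofs occupy the remaining sections, in which $p$ is regular and not symmetric. Passing to a finite branched cover of $B$ preserves the hypotheses and can only shrink $G_n$. We therefore assume that all critical points lie in $\mathcal O(B)$, and that at each puncture $\mathfrak p$ we have $R=u^{-r_{\mathfrak p}}$, with a local coordinate $u$ and a positive integer $r_{\mathfrak p}$. Put $r=\sum r_{\mathfrak p}$. The letter $C$ denotes varying constants that depend only on the family.

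## 4. Symbolic Dynamics at the Punctures

We use itineraries at infinity, as in [Mo1, DP]. Fix a puncture and work in the completed algebraic closure of $\mathbb C((u))$. Write $x\sim y$ if $|x-y|<|y|$. Let $\Sigma$ be the set of roots of $\bar p$, and let $\mathcal D=\{|z|<|R|^d\}$.

For $a\in\Sigma$, the disk $\mathcal D_a=\{|z-aR|<|R|\}$ maps bijectively onto $\mathcal D$, with $p(z)-p(z')\sim\bar p'(a)R^{d-1}(z-z')$. So the words $w\in\Sigma^l$ label disjoint open disks $\mathcal D_w$ of radius $|R|^{d-l(d-1)}$, and $p^l$ maps each of them onto $\mathcal D$. The points with bounded orbits form a Cantor set $J\cong\Sigma^{\mathbb N}$. In particular, $p^n(z)-z$ has simple roots. If the itineraries $a_0a_1\dots$ and $a_0'a_1'\dots$ of $x,x'\in J$ first differ at the index $l=l(x,x')$, then
$$x-x'\sim\frac{(a_l-a_l')\,R^{1-l(d-1)}}{\bar p'(a_0)\cdots\bar p'(a_{l-1})}.\tag{2}$$

The multiplier of an orbit of period $n$ has absolute value $|R|^{n(d-1)}$. Critical points satisfy $|\omega|\le|R|$ and $|\omega_j|=|R|^{d^j}$ for $j\ge1$. Hence $\omega_j$ and $\omega_j-\omega'$ are proper maps $B\to\mathbb C$ of degree $rd^j$, for any critical points $\omega,\omega'$. Moreover, each $\beta_\omega$ has compact support and mass $r$.

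**4.1 Lemma (Discriminants and Itineraries).**
*Let $x$ be a periodic point of degree $D$.*

1. *For every integer $L\ge0$, the discriminant of its minimal polynomial has at most $rD\big((d-1)L-1+Dd^{-L}\big)$ zeros in $B$.*
2. *If $D$ is large and $d^j\le D^{1/3}$, each disk $\mathcal D_w$ with $|w|=j$ contains at most $2Dd^{-j}$ conjugates of $x$.*
3. *If $y\ne x$ is periodic, the mean of $l(\cdot,\cdot)$ over the conjugates of $(x,y)$ is at most $C$.*
4. *The degree $D$ tends to infinity with the period.*

**Proof.** Let $D_w$ count the conjugates in $\mathcal D_w$, and put $V_j=\sum_{|w|=j}(D_w-Dd^{-j})^2$. There are $V_j+D^2d^{-j}-D$ ordered pairs of distinct conjugates with $l\ge j$. By (2), the pole order of the discriminant, divided by $r_{\mathfrak p}$, is at most
$$D(D-1)-(d-1)\sum_{j=1}^L(V_j+D^2d^{-j}-D)=D\big((d-1)L-1+Dd^{-L}\big)-(d-1)\sum_{j=1}^LV_j .$$
The sum of the pole orders over all punctures is the number of zeros, which proves the first claim. This number is non-negative. Taking $L=\lceil\log_dD\rceil$ gives $V_j\le CD\log D$ for $j\le L$, and the second claim follows.

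The third follows in the same way from (2), applied to the norm of $x-y$. It shows that distinct periodic points of degree at most $D$ have $l(x,y)\le CD^2$, so there are only finitely many of them. □

A finite extension $F'/F$ defines a branched cover $B'\to B$. Let $\operatorname{ram}F'$ be its number of ramification points, counted with multiplicity and divided by $[F':F]$. The family over $B'$ is regular, with $r$ replaced by $[F':F]r$. The discriminant bounds the ramification, so Lemma 4.1(1) gives
$$\operatorname{ram}F'(x)-\operatorname{ram}F'\le r\big((d-1)L-1+[F'(x):F']\,d^{-L}\big)\tag{3}$$
for every periodic $x$ and every integer $L\ge0$.

**4.2 Lemma (No Hidden Symmetries).**
*There is a $k_0\ge2$ with the following property. If $\xi\ne1$ and $\xi\Sigma=\Sigma$, then no analytic automorphism of $\mathcal D$ maps $\mathcal D_w$ to $\mathcal D_{\xi w}$ for all words $w$ of length $k_0$.*

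**Proof.** Otherwise, for some $\xi$ there are such automorphisms for arbitrarily long words. They converge on the infinite compact set $J$. By Newton interpolation, they converge uniformly on all smaller closed disks in $\mathcal D$. The limit $\phi$ satisfies $\phi\circ p=p\circ\phi$ on $J$, hence on every $\mathcal D_a$.

The function $y\mapsto\frac1d\sum_{p(z)=y}p(\phi(z))$ extends $\phi$ to a self-map of the larger disk $p(\mathcal D)$. The functional equation persists by the identity theorem. Repeating this, we find that $\phi$ is entire and preserves arbitrarily large disks, so it is affine. As $p$ is centered, $\phi(z)=\xi z$. Thus $p$ is symmetric, a contradiction. □

Call $x,y\in\overline F$ *$N$-independent* if the monomials $x^iy^j$ with $0\le i,j<N$ are linearly independent over $F$.

**4.3 Proposition (Independence of Periodic Points).**
*Let $H$ be large, and let $x,y$ be periodic points of degree at least $e^H$. Suppose that neither is the image of the other under $p^s$ with $0\le s\le\sqrt H$. Then they are $N$-independent for $N=\lfloor\exp H^{2/5}\rfloor$.*

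**Proof.** Otherwise an irreducible $Z\in F[X,Y]$, of degree less than $N$ in each variable, vanishes on the set $A$ of conjugates of $(x,y)$. It involves both variables because $N<e^H$. Put $L=\lfloor H/(3\log d)\rfloor$ and $k=\lceil3\log_dN\rceil$.

Outside of at most $CN^2$ values of $X$, the curve $Z=0$ is a finite étale cover of the $X$-line on which $Z_X\ne0$. Discard the disks $\mathcal D_w$ with $|w|=k$ that contain one of these values. By Lemma 4.1(2), this removes a proportion $O(1/N)$ of $A$.

The residue characteristic is zero. So over each remaining disk, the curve splits into graphs of analytic functions $\phi$ without critical points, and each of these satisfies $\phi(X)-\phi(X')\sim\kappa(X-X')$ for some constant $\kappa$. The graphs divide the rest of $A$ into at most $CN^4$ classes. By (2), each class with at least two elements has an integer $\tau$ such that $l(y_1,y_2)=l(x_1,x_2)+\tau$ for any two of its elements.

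Call a level $l\le L-k_0$ *full* for the first coordinate of an element if its first $l$ letters are followed, within its class, by all $d^{k_0}$ words of length $k_0$. Use the same definition for the second coordinate.

In one class, at most $k_0d^Le^{-\Theta/C}$ words of length $L$ have $\Theta$ or more levels that are not full. Indeed, at least $\Theta/k_0$ of these levels lie in one residue class modulo $k_0$. Descend the tree of the class at random, choosing uniformly at each step among the descendants at the next level in this residue class. We reach the given word with probability at least $d^{-L}(1-d^{-k_0})^{-\Theta/k_0}$, which proves the bound.

Take $\Theta=C'\log N$ with $C'$ large. By Lemma 4.1(2), at least half of the elements of $A$ have fewer than $\Theta$ non-full levels in each coordinate. Fix such an element, with itineraries $(a_i)$ and $(b_i)$. Both coordinates have a full level at most $\Theta$, so $|\tau|\le\Theta$.

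Let $l$ be full for the first coordinate. By (2), another element of the class that splits off at level $l$ satisfies
$$b'_{l+\tau}-b_{l+\tau}=\xi\,(a'_l-a_l),\qquad \xi\sim\kappa R^{\tau(d-1)}\frac{\prod_{i<l+\tau}\bar p'(b_i)}{\prod_{i<l}\bar p'(a_i)},\quad \xi\in\mathbb C .$$
All letters occur, and $\Sigma$ has barycenter $0$. Hence $\xi\Sigma=\Sigma$, and the letters at this level correspond by multiplication by $\xi$.

Since $\bar p(\xi z)=\xi^d\bar p(z)$, the factor at the next level is $\xi^d$, whichever letter was chosen. If $\bar p(0)\ne0$, then $\xi^d=1$. Otherwise $\bar p'(0)\ne0$ and $\xi^d=\xi$. In that case $p^{l+\tau}\circ\phi\circ p^{-l}$ is an automorphism of $\mathcal D$ that multiplies all words of length $k_0$ by $\xi$, and Lemma 4.2 gives $\xi=1$. In both cases $b_{l+1+\tau}=a_{l+1}$.

So $a_l=b_{l+\tau}$ for all but $O(\Theta)$ indices $l<L$. Summing along the runs of agreement, our element $(x_1,y_1)$ satisfies
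$$\sum_{l<L}l\big(p^l(x_1),p^{l+\tau}(y_1)\big)\ge L^2/(C\Theta),$$
where negative iterates are taken within the periodic orbit. On the other hand, $\Theta\le\sqrt H$, so Lemma 4.1(3) applies for each $l<L$ and each $|\tau|\le\Theta$. Averaging over $A$ gives $L^2/\Theta\le CL\Theta$. This is false for large $H$. □

## 5. The Geometry of Typical Parameters

We need a quantitative form of the similarity between parameter space and dynamical plane; compare [Ta, JX1].

Choose a finite morphism $t\colon B\to\mathbb C$ with no critical point on $S$. Since $S$ is compact and nowhere dense, an open dense set of linear projections of $B$ will do. We use $t$ as local coordinate near $S$ and denote derivatives in it by a dot. All estimates take place on fixed compact sets, on which $g_c(z)$ has a Hölder exponent $\alpha\le1$.

Let $T$ be large and $\eta=e^{-T}$. Fix a small constant $\gamma>0$, to be specified in Section 6, and put
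$$\sigma=\eta^{2\gamma},\qquad s=T^{-3/\alpha},\qquad j_1=\lceil\log_ds^{-4}\rceil,\qquad j_2=\lceil\log_d\eta^{-3}\rceil .$$
For a disk or square $\Delta$, we write $a\Delta$ for the concentric one that is $a$ times as large.

**5.1 Lemma (Typical Parameters).**
*Outside of a set of $\beta_\omega$-measure $o(1/T)$, every $c\in S_\omega$ has the following properties.*

(a) *For $j_1\le j\le j_2$, the function $\omega_j$ maps a neighborhood of $c$ conformally onto $D(\omega_j(c),s)$, and $|\dot\omega_j(c)|\ge T$.*

(b) *Let $\delta_j$ be the minimum of $1$ and all distances $|\omega_j(c)-\omega'(c)|$ to critical points, omitting $\omega'=\omega$ if $j=0$. Then $\delta_j\ge\eta^\gamma$ for $0\le j\le j_2$, and $\prod_{1\le j<j_1}\delta_j\ge\eta^\gamma$.*

**Proof.** (a) We count ramified preimages, as in [Ly]. Cover $\omega_j(S_\omega)$ by disks $\Delta$ of radius $s$ whose doubles have bounded overlap. Let $Y_\Delta$ be the union of those components of $\omega_j^{-1}(2\Delta)$ that contain a critical point of $\omega_j$. A component of degree $k\ge2$ contains at least $k/2$ of the $O(d^j)$ critical points. So the degrees of all $Y_\Delta$ add up to $O(d^j)$.

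Use the test functions $\chi(c)\chi_\Delta(\omega_j(c))\mathbf 1_{Y_\Delta}$. Here $\chi$ runs through a partition of unity at scale $s$ near $S_\omega$, and $\chi_\Delta$ is a cutoff supported in $2\Delta$ and equal to $1$ on $\Delta$. If the support of such a function meets $S_\omega$, then $g_\omega=d^{-j}g_c(\omega_j)\le Cd^{-j}s^\alpha$ on this support. Integrating by parts, the first condition fails on a set of measure at most
$$Cd^{-j}s^\alpha\sum_\Delta\int s^{-2}(1+|\dot\omega_j|^2)\le Cd^{-j}s^\alpha(s^{-2}+d^j)\le CT^{-3},$$
where the integrals are over the parts of $Y_\Delta$ near $S_\omega$.

If the first condition holds, the inverse branch maps $D(\omega_j(c),s/C)$ into a coordinate chart by the Schwarz lemma, so Koebe's theorem applies. If also $|\dot\omega_j(c)|<T$, then $g_\omega\le Cd^{-j}$ on a disk of radius $s/(CT)$ around $c$. Such parameters have total measure at most $CT^2s^{-2}d^{-j}\le CT^{-4}$. Summing over $j\le j_2=O(T)$ proves (a).

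(b) The case $j=0$ follows from (1). For $j\ge1$, put $h_j=\omega_j-\omega'$. The sets $\{|h_j|\le2\}$ lie in a fixed compact set. Let $\rho\le1$. On $\{|h_j|\le2\rho\}$ we have $|d^jg_\omega-g_{\omega'}|\le C\rho^\alpha$. The Laplacian of a cutoff $\chi(h_j/\rho)$ has total variation $O(d^j)$. Therefore
$$\beta_\omega\{|h_j|\le\rho\}\le d^{-j}\beta_{\omega'}\{|h_j|\le2\rho\}+C\rho^\alpha.\tag{4}$$

As in [DF], the subharmonic functions $w_j=d^{-j}\log|h_j|$ are locally bounded above and converge to $g_\omega$ on $\{g_\omega>0\}$. So they are relatively compact in $L^1_{\rm loc}$. Let $w$ be a subsequential limit. On the open set $\{w<0\}$ we have $g_\omega=0$, and $h_j\to0$ along the subsequence by Hartogs' lemma. Hence $g_{\omega'}=0$ there, and $\beta_{\omega'}\{w<0\}=0$. Consequently
$$\beta_{\omega'}\{w_j\le-\tau\}\to0\quad\text{as }j\to\infty,\text{ for each }\tau>0.\tag{5}$$

Write $j=\lfloor\log_dT\rfloor+k$, and apply (4) with $\rho=e^{-\tau_j}$, where
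$$\tau_j=\tfrac14\gamma T\max\big((1+|k|)^{-2},\,T^{-1/2}\big).$$
The terms $C\rho^\alpha$ add up to $o(1/T)$. The others add up to at most
$$\frac dT\sum_kd^{-k}\,\beta_{\omega'}\Big\{w_j\le-\frac{\gamma\,d^{-k}}{8(1+|k|)^2}\Big\}.$$
By (1), this series is dominated by a convergent series over $k\in\mathbb Z$ that does not depend on $T$. By (5), each term tends to $0$ as $T\to\infty$. So the total is $o(1/T)$. Finally, $\tau_j\le\gamma T$ and $\sum_{j<j_1}\tau_j\le\gamma T$. □

Take a square grid of mesh $\eta$ in $\mathbb C$. By averaging over translations, we may assume that the parameters within $2T^{-2}\eta$ of the grid lines have measure $O(T^{-2})$ for all $\beta_\omega$. By a *square* we mean a lift under $t$ of an open grid square that meets $S$. There are $O(\eta^{-2})$ squares.

**5.2 Lemma (Good Squares).**
*For each $\omega$, all squares except some of total $\beta_\omega$-measure $o(1/T)$ are good for $\omega$, in the following sense. The square $U$ has an integer $\ell$ and a disk $\Delta$ of radius $O(\sigma)$, lying in a fixed bounded set, such that:*

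1. *$\eta^{-\kappa}\le d^\ell\le d\eta^{-3}$, where $\kappa>0$ does not depend on $\gamma$;*
2. *$\omega_\ell$ is univalent on $U$, with image in $10^{-d}\Delta$; its derivative is constant up to a factor $1+o(1)$, of modulus comparable to $\sigma/\eta$;*
3. *for $c\in U$, the component $\Omega_c$ of $p_c^{-\ell}(\Delta)$ containing $\omega(c)$ maps onto $\Delta$ with degree $e_\omega$, and on it*
$$p_c^\ell(z)-\omega_\ell(c)=A(c)\,(z-\omega(c))^{e_\omega}(1+o(1))$$
*uniformly, with $A$ holomorphic and nowhere zero;*
4. *$\operatorname{diam}\Omega_c\le\sigma$, and for $0\le j\le\ell$ the set $p_c^j(\Omega_c)$ has distance greater than $\sigma$ from all critical points, other than $\omega(c)$ if $j=0$.*

*Moreover, summing over the good squares,*
$$\sum_Ud^{-\ell}\le CT\sigma^{-2}.\tag{6}$$

**Proof.** Discard the squares that contain no parameter $c_0$ as in Lemma 5.1. If $\eta|\dot\omega_{j_2}(c_0)|<\sigma$, then Koebe's theorem shows that $\omega_{j_2}$ is bounded on $3U$, so $\beta_\omega(U)\le C\eta^3$. Discard these squares too.

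For the others, let $\ell\le j_2$ be minimal with $\eta|\dot\omega_\ell(c_0)|\ge\sigma$. Along bounded orbit segments we have
$$\dot\omega_{j+1}=p'(\omega_j)\,\dot\omega_j+O(1).\tag{7}$$
This gives property 1, as well as $\ell>j_1$ and $\eta|\dot\omega_\ell(c_0)|\le C\sigma$.

Since $\sigma=o(s)$, Koebe's theorem gives $\dot\omega_j=(1+o(1))\dot\omega_j(c_0)$ on $U$ for $j_1\le j\le\ell$. This yields property 2, with $\Delta$ centered at $\omega_\ell(c_0)$. For $j\le j_1$, (7) gives $|\dot\omega_j|\le T^C$ on $U$. Hence the inequalities in Lemma 5.1, for $j\le\ell$, hold throughout $U$ up to a factor $2$.

Fix $c\in U$ and put $\Lambda_j=|(p_c^{\ell-j})'(\omega_j)|$. For $j\ge j_1$, we have $p'(\omega_j)=(1+O(1/T))\dot\omega_{j+1}/\dot\omega_j$ by (7). So $\Lambda_j$ is comparable to $|\dot\omega_\ell/\dot\omega_j|\ge1/2$. For $1\le j<j_1$, Lemma 5.1(b) now gives
$$\Lambda_j\ge\eta^{d\gamma}\,T^{-C}\sigma/\eta\ge\eta^{-1/2},$$
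provided $\gamma$ is small.

Pull $\Delta$ back along $\omega_{\ell-1},\dots,\omega_1$. By induction, the $j$-th domain has diameter at most $C\sigma/\Lambda_j\le C\sigma$. Each step is univalent with distortion $1+O(\eta^\gamma)$, because the critical points are at distance at least $\eta^\gamma/2$ from $\omega_j$. The total distortion is $1+o(1)$, and the domain around $\omega_1$ has diameter $O(\eta^{1/2})$.

On $D(\omega,\sigma)$, the function $p_c(z)-\omega_1$ equals its leading Taylor term up to a factor $1+o(1)$. On the circle $|z-\omega|=\sigma/2$, its modulus is at least $\sigma^d/C$, which is much larger than $\eta^{1/2}$ for small $\gamma$. This proves properties 3 and 4.

For fixed $\ell$, the images $\omega_\ell(U)$ have area at least $\sigma^2/C$ and cover each point at most $rd^\ell$ times. This proves (6). □

## 6. Counting Branch Points

Until Theorem 6.4, assume that $B$, $p$, $t$, the punctures, their local coordinates and the roots of all $\bar p$ are defined over a number field $\mathbf k$.

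**6.1 Proposition (Lower Bound for Ramification).**
*There is a constant $C_1\ge1$ with the following property. Let $H^{1/3}\le T\le H/C_1$ and $N=\lceil e^{10T}\rceil$. Let $x_1,\dots,x_m$ be distinct periodic points of degree at least $e^H$, with $m\le H^2$. Suppose that for any two of them, either they are $N$-independent, or one is the image of the other under at most $H/C_1$ iterations. Then, uniformly as $H\to\infty$,*
$$\operatorname{ram}F(x_1,\dots,x_m)\ge m\big((d-1)r-o(1/T)\big).$$

The proof needs two lemmas. Let $\pi\colon B'\to B$ be the cover with function field $F(x_1,\dots,x_m)$. The first lemma uses an energy estimate as in [FR] and a determinant argument in the spirit of [BP].

**6.2 Lemma (Distribution of Conjugates).**
*Every square $U$ has a parameter $c_U\in\frac12U$, not a branch value of $\pi$, with the following properties. Let $\mathbf E$ and $\mathbf P$ denote mean and proportion over $\pi^{-1}(c_U)$, and write $g=g_{c_U}$ and $\mu=\mu_{c_U}$.*

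1. *For Lipschitz functions $\varphi$ supported in a fixed bounded set,*
$$\Big|\mathbf E\,\varphi(x_i)-\int\varphi\,d\mu\Big|\le C\operatorname{Lip}(\varphi)\,e^{-H/3}.$$
2. *If $x_i,x_j$ are $N$-independent and $E,E'$ are disks in a fixed bounded set, then*
$$\mathbf P(x_i\in E,\ x_j\in E')\le C\sup_{2E}g\cdot\sup_{2E'}g+\eta^3 .$$

**Proof.** Suppose $0\ne h\in\mathcal O(B)$ is a polynomial in periodic points, of degree at most $M$, with integer coefficients of total absolute value at most $e^M$. By Hensel's lemma, all periodic points have expansions in $\mathbf k((u))$ at a puncture. So $h$ is defined over $\mathbf k$.

Periodic points are bounded by the escape radius at every place. Hence the norm of $h$ in $\mathbf k[t]$ has degree at most $CM$, and its coefficients are bounded by $C_v^M$ at each place $v$, with $C_v=1$ for almost all $v$. By the product formula, its leading coefficient has complex modulus at least $e^{-CM}$. Also $\log|h|\le CM$ on compact sets. It follows that the mean of $\log|h|$ over $\frac12U$ is at least $-CMT$. By Markov's inequality, for any $H^4$ such functions we can choose $c_U$ so that each satisfies
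$$\log|h(c_U)|\ge-CMH^5.\tag{8}$$
We will use at most $m^2$ functions.

For an integer $a=\sum a_ld^l$ written in base $d$, let $f_a(z)=\prod_l(p^l(z))^{a_l}$. This is a monic polynomial of degree $a$.

For the first claim, let $D$ be the degree of $x_i$. Its discriminant is the square of the determinant of $f_0,\dots,f_{D-1}$ at the conjugates. So (8) applies with $M=CD\log D$. Let $\nu$ be the average of the uniform measures on circles of radius $D^{-1/\alpha}$ around the values of the conjugates at $c_U$. The logarithmic energy satisfies
$$I(\nu-\mu)=I(\nu)+2\int g\,d\nu\le CH^5(\log D)/D .$$
The claim follows from $|\int\varphi\,d(\nu-\mu)|\le C\|\nabla\varphi\|_2\,I(\nu-\mu)^{1/2}$.

For the second claim, independence provides $N^2$ conjugates $(x,y)$ of $(x_i,x_j)$ for which the rows $(f_a(x)f_b(y))_{a,b<N}$ have non-zero determinant. Apply (8) to the product of all Galois conjugates of this determinant. The mean of their values $\log|\det|$ at $c_U$ is then at least $-CN^2H^6$.

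For $a<N$ we have $|f_a|\le N^Ce^{Ng}$. So on $E$, the Taylor polynomial of $f_a$ with $k=\lceil2N\sup_{2E}g+2\sqrt N\rceil$ terms has error at most $N^Ce^{-\sqrt N}$. Define $k'$ similarly for $E'$. Up to an error of this size, all rows with $(x,y)\in E\times E'$ lie in one subspace of dimension at most $kk'$. All entries are at most $N^C$, since periodic points lie in $K_{c_U}$. If there are $k''$ such rows, multilinearity and Hadamard's inequality give
$$\log|\det|\le CN^2H-\sqrt N\,(k''-kk').$$
The mean of $k''$ over the conjugates is $N^2\mathbf P(x_i\in E,x_j\in E')$. So this proportion is at most $kk'/N^2+CH^6/\sqrt N$, which proves the claim. □

**6.3 Lemma (Functions Omitting a Continuum).**
*Let $\Gamma\subset\mathbb C$ be closed, connected and unbounded. Let $Y\to U$ be a connected branched cover of degree at most $d$, and let $X\colon Y\to\mathbb C\setminus\Gamma$ be holomorphic. Consider a path in $Y$, starting at $y_0$, whose projection satisfies $\int|dc|/\operatorname{dist}(c,\partial U)\le\Lambda$. Along this path,*
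$$|X-X(y_0)|\le e^{C(\Lambda+1)}\operatorname{dist}(X(y_0),\Gamma).$$

**Proof.** Let $z_0\in\Gamma$ be closest to $X(y_0)$. The component of $\mathbb C\setminus\Gamma$ containing $X(Y)$ is simply connected. On it, take the branch $\psi$ of $\sqrt{(z-z_0)/(X(y_0)-z_0)}$ with $\psi(X(y_0))=1$. Its image contains $D(1,1/3)$ and therefore omits $D(-1,1/3)$.

Thus $1/(1+\psi\circ X)$ is bounded by $3$. Its values are the roots of a monic polynomial of degree at most $d$ with uniformly bounded holomorphic coefficients on $U$. By Cauchy's estimate and continuity of roots, there is a $\Lambda_0=\Lambda_0(d)>0$ such that $|X-X(y_0)|\le|X(y_0)-z_0|$ if $\Lambda\le\Lambda_0$. So the distance to $\Gamma$ at most doubles along such a path. Subdividing the path proves the lemma. □

**Proof of Proposition 6.1.** Choose $\gamma$ small enough for Lemma 5.2, and so that $4\gamma<\min(\alpha/3,\kappa)$. Put $\delta=\eta^{\alpha/3}$. Let $U$ be good for $\omega$, and use the notation of Lemmas 5.2 and 6.2, with $e=e_\omega$.

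*Test functions.* Let $\Gamma$ be the closure of $\{g>C\eta^\alpha\}$, with $C$ so large that $\Gamma$ avoids $K_c$ for all $c\in U$. It is connected by the maximum principle. A disk of radius $\delta/2$ whose double avoids $\Gamma$ has $\mu$-measure $O(\eta^\alpha)$. Hence
$$\mu\{\operatorname{dist}(\cdot,\Gamma)\ge\delta\}\le C\eta^\alpha\delta^{-2}=C\delta .$$
Let $\theta$ be a cutoff that equals $1$ within distance $\delta$ of $\Gamma$ and $0$ beyond distance $2\delta$. Let $\chi$ be a smooth cutoff on $U$ that equals $0$ within $T^{-2}\eta$ of $\partial U$ and $1$ beyond $2T^{-2}\eta$. Define
$$\varphi_\omega=\big(\theta\cdot(\chi\circ\omega_\ell^{-1})\big)\circ p_{c_U}^\ell\quad\text{on }\Omega_{c_U},$$
extending all functions by zero. Then $0\le\varphi_\omega\le1$ and $\operatorname{Lip}(\varphi_\omega)\le e^{CT}$.

On $U$ we have $g\circ\omega_\ell=d^\ell g_\omega+O(\eta^\alpha)$. Integrating against $dd^c\chi$ gives
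$$\int\chi\circ\omega_\ell^{-1}\,d\mu=d^\ell\int\chi\,d\beta_\omega+O(T^2\eta^\alpha).$$
If $C_1$ is large, Lemma 6.2(1) therefore yields
$$\mathbf E\,\varphi_\omega(x_i)\ge e\int\chi\,d\beta_\omega-C\delta d^{-\ell}-\eta^3.\tag{9}$$

*Passages force branching.* Let $y_0\in\pi^{-1}(c_U)$ satisfy $\varphi_\omega(x_i(y_0))>0$. We claim that the component $Y$ of $\pi^{-1}(U)$ containing $y_0$ has degree at least $e$.

Suppose not, and put $X=p^\ell(x_i)$. Then $X(y_0)=\omega_\ell(c_*)$ for some $c_*\in U$ at distance at least $T^{-2}\eta$ from $\partial U$. Take a circle around $c_*$, of radius between $T^{-2}\eta/3$ and $T^{-2}\eta/2$, that avoids the branch values. Move from $c_U$ along a segment to this circle, and then around it until the lift to $Y$ closes up. This takes $k$ turns, with $1\le k<e$.

Lemma 6.3 applies with $\Lambda=O(\log T)$. Along the lift, $X$ stays within $T^C\delta=o(T^{-2}\sigma)$ of $\omega_\ell(c_*)$. So $X$ stays in $\Delta$, and by continuity $x_i$ stays in $\Omega_c$. Along the closed lift, $X-\omega_\ell(c)$ has winding number $k$ by Lemma 5.2(2). But this number is divisible by $e$ by Lemma 5.2(3). This proves the claim.

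*Double passages are rare.* Suppose $U$ is also good for $\omega'$, with data $\ell'$ and $\Omega'_c$. We claim that for $(i,\omega)\ne(j,\omega')$,
$$\mathbf E\,\varphi_\omega(x_i)\varphi_{\omega'}(x_j)\le Cd^{-\ell-\ell'}+\eta^3.\tag{10}$$
By Lemma 5.2(2) and (3), the support of $\varphi_\omega$ lies in a disk $E$ with $2E\subset\Omega_{c_U}$, and $g\le Cd^{-\ell}$ there. So Lemma 6.2(2) gives (10) if $x_i,x_j$ are $N$-independent.

Otherwise, say $x_j=p^k(x_i)$ with $0\le k\le H/C_1$. If $k\le\ell$, the product vanishes by Lemma 5.2(4). If $k>\ell$, then
$$\int\varphi_\omega\cdot(\varphi_{\omega'}\circ p^k)\,d\mu\le e\,d^{-\ell}\mu(\Omega'_{c_U})\le Cd^{-\ell-\ell'}.$$
The integrand has Lipschitz constant at most $e^{CH/C_1}$, so Lemma 6.2(1) gives (10) for large $C_1$.

*Summation.* A connected cover of $U$ of degree $k$ has at least $k-1$ ramification points. So $U$ contributes at least $\mathbf E(1-1/\deg Y)$ to $\operatorname{ram}$.

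Numbers $v_a\in[0,1]$ always satisfy $\sum v_a-\sum_{a<b}v_av_b\le1$. Using the branching claim for the largest $e_\omega$ that occurs, we obtain at each point of $\pi^{-1}(c_U)$
$$1-\frac1{\deg Y}\ \ge\ \sum_{(i,\omega)}\Big(1-\frac1{e_\omega}\Big)\varphi_\omega(x_i)-\sum_{(i,\omega)\ne(j,\omega')}\varphi_\omega(x_i)\varphi_{\omega'}(x_j).$$
Only those critical points for which $U$ is good appear here. Take means and sum over $U$. By (6), (9), (10) and the choice of the grid,
$$\operatorname{ram}F(x_1,\dots,x_m)\ge m\sum_\omega(e_\omega-1)\big(r-o(1/T)\big)-Cm^2\big(T\sigma^{-2}(\delta+\eta^\kappa)+\eta\big).$$
The last bracket is exponentially small in $T$, while $m\le T^6$. Since $\sum(e_\omega-1)=d-1$, the proposition follows. □

**6.4 Theorem (Multiple Transitivity).**
*Let $p$ be any regular family over $\mathbb C$ that is not symmetric, and fix $k\ge1$. For large $n$, the group $G_n$ is transitive on the $k$-tuples of points of exact period $n$ that lie on distinct orbits.*

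**Proof.** We may specialize the constants to $\overline{\mathbb Q}$ so that the curve stays smooth and irreducible and the family stays regular and not symmetric. All $P_n$ remain separable, so specialization can only shrink their Galois groups. We may thus use Proposition 6.1. By Proposition 4.3, its independence hypothesis holds automatically for $T=H^{1/3}$.

Let $x$ have period $n$ and degree $e^H$. By Lemma 4.1(4), $H\to\infty$ with $n$. Apply Proposition 6.1, with $T=H^{1/3}$, to $m=\min(n,\lfloor2H\rfloor)$ points on the orbit of $x$. Comparison with (3), for $L=\lceil H/\log d\rceil$, gives
$$(1-o(1))\,m\le H/\log d+1 .$$
Hence $m=n$, and $x$ has degree $d^{(1-o(1))n}$.

From now on take $H=\frac34n\log d$. Let $x,y$ lie on different orbits of period $n$, and apply the proposition with $T=H^{1/3}$ to all $2n$ points of these orbits. Since $\operatorname{ram}F(x)\le(d-1)rn$, inequality (3) for $F'=F(x)$ gives $[F(x,y):F(x)]=d^{(1-o(1))n}$.

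We can now use a much larger $T$. Take $T=H/C_2$, with $C_2\ge C_1$ so large that $N\le\min(d^{H/C_1},d^{n/4})$. Points on different orbits are $N$-independent by the two degree bounds. If $y=p^j(x)$ with $H/C_1<j\le n/2$, then the monomials $x^ay^b$ with $a,b<N$ are polynomials in $x$ of distinct degrees less than $d^{3n/4}$. So such points are $N$-independent too.

Proposition 6.1 therefore applies to all $kn$ points on $k$ distinct orbits, represented by $x_1,\dots,x_k$. Since $T$ is comparable to $n$, its total error is $o(1)$. Let $D_i\le d^n$ be the degree of $x_i$ over $F(x_1,\dots,x_{i-1})$. Using (3) with $L=n$, we obtain
$$kn(d-1)r-o(1)\le r\sum_{i=1}^k\big((d-1)n-1+D_id^{-n}\big).$$
Thus every $D_i$ exceeds $d^n/2$ for large $n$, for every choice of the points. There is room for only one orbit of this size under the stabilizer of $x_1,\dots,x_{i-1}$. The theorem follows by induction on $i$. □

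## 7. Parabolic Parameters and Permutations

**7.1 Lemma (Small Loops).**
*A small loop around $c_*\in B$ affects at most $2d$ orbits of period $n$. Its value under $\operatorname{rot}$ is*
$$\sum m\,\nu\,j .$$
*The sum has at most $d-1$ terms. It runs over the orbits of $p_{c_*}$ whose period $m$ is a proper divisor of $n$ and whose multiplier $\zeta$ has order $n/m$. Here $\zeta^j=e^{2\pi im/n}$, and $\nu$ is the order of vanishing of $\lambda(c)-\zeta$, where $\lambda(c)$ is the continued multiplier.*

**Proof.** Only orbits that converge to parabolic orbits are affected. A parabolic orbit with $k$ cycles of petals absorbs at most $k+1$ orbits of period $n$, and there are at most $d-1$ cycles of petals in total.

Orbits whose limit has exact period $n$ contribute nothing to $\operatorname{rot}$: choose their base points near one point of the limit orbit. Every other limit is an orbit as in the statement. Let $z_0(c)$ be the continuation of one of its points, and use the local coordinate
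$$\psi(z)=\frac mn\sum_{0\le k<n/m}\zeta^{-k}\big(p^{km}(z)-z_0\big).$$
On nearby points of period $n$ we have $\psi\circ p^m=\zeta\psi$. By Weierstrass preparation for $(p^n(z)-z)/(z-z_0)$, the product of $\psi$ over these points is a unit times $\lambda^{n/m}-1$.

Choose the base points $z_O$ of the collapsing orbits near $z_0$. Then $(\prod_O\psi(z_O))^{n/m}$ vanishes to order $\nu$. So the loop multiplies $\prod_O\psi(z_O)$ by $e^{2\pi i\nu m/n}=\zeta^{\nu j}$, and these orbits contribute $m\nu j$. □

Choose a point of $S$ that belongs to as few of the sets $S_\omega$ as possible. Let $V$ be a small disk around it that avoids the other sets. By minimality, each $S_\omega$ either misses $V$ or contains $S\cap V$.

The next lemma adapts McMullen's construction of small Mandelbrot sets [Mc] so as to obtain all large periods.

**7.2 Lemma (Non-Degenerate Bifurcations).**
*For all large $m$, the disk $V$ contains:*

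1. *a parameter around which a small loop interchanges two orbits of exact period $m$;*
2. *for each $\zeta$ with $|\zeta|=1$ and $\operatorname{Re}\zeta\le0$, a parameter at which the multiplier of an orbit of exact period $m$ equals $\zeta$ and has non-zero derivative.*

**Proof.** Choose $\omega$ and $c_0\in S_\omega\cap V$ such that, at $c_0$, distinct critical points remain distinct, no critical point maps to a critical or fixed point under iteration, and no fixed point has multiplier $1$. This excludes only countably many parameters.

There is then a repelling fixed point $z_*$. Choose a backward orbit of $\omega$ and a non-constant backward orbit $(z_{-i})$ of $z_*$, both converging to $z_*$. Near $c_0$, they move holomorphically and contain no critical point other than the initial point $\omega$.

By Montel's theorem, some $\omega_k-z_*$ has a zero $c_1$ near $c_0$. By Hurwitz's theorem, there are parameters $c_2\ne c_1$, arbitrarily close to $c_1$, at which $\omega_k$ equals some $z_{-i}$. If $c_2$ is close enough, then none of $\omega_1,\dots,\omega_k$ is critical. Take $c_2$ as the origin of the parameter, and increase $k$ so that $\omega_k(0)=z_*(0)$.

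Let $w$ be a linearizing coordinate at $z_*$, with multiplier $\lambda_*(c)$. Put $y=z-\omega(c)$ and $e=e_\omega$. Then
$$w(p^k(z))=b(c)+A(c,y)y^e,$$
where $A(0,0)\ne0$ and $b$ has a zero of finite order $\nu$ at $0$. Some point $w_0(c)\ne0$ in the linearizing disk maps to $\omega(c)$ under an iterate $p^{k'}$ that is locally univalent there. For $m=k+j+k'$, the return map is therefore
$$y\mapsto\Psi_c\big(h_j(c)+\lambda_*(c)^jA(c,y)y^e\big),\qquad h_j=\lambda_*^jb-w_0,$$
with $\Psi_c(0)=0$ and $\Psi_c'(0)\ne0$.

In the variable $\tilde c=\lambda_*(0)^{j/\nu}c$, the functions $h_j$ converge to $\text{const}\cdot\tilde c^{\,\nu}-w_0(0)$, which has a simple zero. Near this zero, $h_j$ is a parameter coordinate. Put
$$\theta^{1-e}=\Psi_0'(0)\lambda_*(0)^jA(0,0),\qquad y=\theta Y,\qquad v=\Psi_0'(0)h_j/\theta .$$
As $j\to\infty$, the return maps converge to $Y^e+v$, locally uniformly in $(Y,v)$. Their fixed points have exact period $m$, since the intermediate points stay away from $\omega$.

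The limiting fixed point curve is $v=Y-Y^e$, with multiplier $eY^{e-1}$. Its projection to $v$ has simple critical points where the multiplier is $1$. Where the multiplier is $\zeta$, it is a local coordinate for $v$. Both claims follow by Hurwitz's theorem, uniformly in $\zeta$. □

**7.3 Corollary (Even Permutations).**
*For large $n$, we have $W_n'\subset G_n$.*

**Proof.** The loop in Lemma 7.2(1) moves an orbit and affects at most $2d$ orbits. By Theorem 6.4, $G_n$ contains all $W_n$-conjugates of this permutation. They generate a normal subgroup of $W_n$, which contains $W_n'$ by Section 2. □

Several critical points may bifurcate at the same parameter. We now use Corollary 7.3 to control this in $V$. Call an attracting orbit at a parameter in $V$ *permanent* if it continues holomorphically as an attracting orbit over all of $V$.

**7.4 Lemma (One Bifurcation at a Time).**
*There is an $m_0$ with the following properties.*

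1. *If a parameter in $V$ has two non-permanent attracting orbits, then both have period less than $m_0$.*
2. *Let $c_*\in V$ and $n\ge1$. For $c$ near $c_*$, consider the orbits of period dividing $n$ whose multipliers tend to the unit circle as $c\to c_*$. If two of them have period at least $m_0$, then there are no others.*

**Proof.** First, every attracting orbit at a parameter $c\in S\cap V$ is permanent. Indeed, it attracts a critical point $\omega$. Then $c\notin S_\omega$, so $S_\omega$ misses $V$ and $g_\omega=0$ on $V$. By Vitali's theorem, the orbit of $\omega$ converges on $V$ to a holomorphic periodic orbit. This orbit is nowhere repelling, since otherwise $\omega$ would be preperiodic on an open set. By the maximum principle it is everywhere attracting.

Now let $O_1,O_2$ be distinct non-permanent attracting orbits at a parameter in $V$, with periods $n_1\le n_2$ and multipliers $\lambda_1,\lambda_2$. The parameter lies in a component $V'$ of $V\setminus S$. The family is stable on $V'$ and no multiplier is constant, so all continuations of these orbits within $V'$ remain attracting [MSS]. By the previous paragraph, $|\lambda_1|$ and $|\lambda_2|$ tend to $1$ at each of the infinitely many points of $\partial V'\cap V$.

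Let $Z\subset\mathbb P^1\times\mathbb P^1$ be the irreducible curve traced by $(\lambda_1,\lambda_2)$. It has infinitely many points fixed by $(\lambda_1,\lambda_2)\mapsto(1/\bar\lambda_1,1/\bar\lambda_2)$, so it is invariant under this involution. Both multipliers have their poles exactly over the punctures. Hence they also have the same zeros.

At a zero of $\lambda_1$, all conjugates of $O_2$ over the field of definition of $O_1$ are therefore superattracting. Superattracting orbits do not collide, so there are at most $d-1$ such conjugates. But if $n_2$ is large, Corollary 7.3 gives at least $N_{n_2}-1$ of them. This is clear for $n_1=n_2$. For $n_1<n_2$, the stabilizer of $O_1$ has index less than $N_{n_2}$, so it still induces all even permutations of the orbits of period $n_2$. This proves the first claim.

For the second, group the orbits into cycles under the small loop. On a cycle of $b$ orbits, the multiplier is a non-constant holomorphic function of $(c-c_*)^{1/b}$. So on a small circle around $c_*$, an average of $b/2+o(1)$ of these orbits are attracting, and at least one is attracting on a fraction at least $1/2-o(1)$ of the circle.

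Suppose $k\ge2$ of the orbits have period at least $m_0$. By the first claim, whenever one of these is attracting, no other orbit under consideration is. This happens on a fraction $k/2+o(1)$ of the circle. Hence $k=2$, and there is no room for a further orbit. □

**Proof of Theorem 3.2.** Enlarge $m_0$ so that Lemma 7.2 holds for $m\ge m_0$, and let $n$ be large. Irreducibility is the case $k=1$ of Theorem 6.4.

By Lemmas 7.4(2) and 7.1, the loop in Lemma 7.2(1) for $m=n$ interchanges two orbits, fixes all others, and has $\operatorname{rot}=0$. Together with Corollary 7.3, this proves the first claim. The index $I_n$ of $G_n$ in $W_n$ is thus a divisor of $n$ that divides $\operatorname{rot}\pi$ for all $\pi\in G_n$.

Let $q$ be a prime dividing $I_n$, and write $n=mq^a$ with $q\nmid m$. Suppose $m\ge m_0$. Apply Lemma 7.2(2) to a primitive $q^a$-th root of unity $\zeta$ with $\operatorname{Re}\zeta\le0$. At this parameter, an orbit of period $n$ collapses onto the orbit of period $m$. By Lemma 7.4(2), the sum in Lemma 7.1 has the single term $mj$. This is prime to $q$, a contradiction.

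So $m<m_0$. For $n>m_0^2$, at most one prime has this property, and $I_n$ is a power of it. It remains to bound $I_n$, since this also bounds $q$.

Suppose $I_n\to\infty$ along a sequence. Fix a fixed point $x\in\overline F$, and choose parameters $c_n$ at which a branch of its multiplier $\lambda_x$ equals $e^{2\pi i/n}$. For large $n$, this is not a critical value of $\lambda_x$. So $x$ contributes the term $1$ in Lemma 7.1.

Pass to a subsequence along which the number of terms is constant, and each further term is of one of two kinds. Either its period $m'$ tends to infinity, or $m'$ is constant and the term comes from one fixed pair $(x,O)$ over $\overline F$.

For the second kind, the curve traced by $(\lambda_x,\lambda_O)$ contains infinitely many pairs of roots of unity. By the theorem of Ihara, Serre and Tate [La], an irreducible curve with this property satisfies $\lambda_x^k\lambda_O^l=1$ for some integers $(k,l)\ne(0,0)$. Comparing pole orders gives
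$$\lambda_O=\xi\,\lambda_x^{m'}\tag{11}$$
with a root of unity $\xi$. Let $Q$ be a common order of these $\xi$. For such a term, (11) gives $\nu=1$ and $Qm'j\equiv Qm'\pmod n$.

The periods of the first kind divide $mq^a$ with $m<m_0$. So they are divisible by powers of $q$ that tend to infinity, and so is $I_n$. Hence powers of $q$ tending to infinity divide the fixed positive integer $Q(1+\sum m')$, where the sum is over the terms of the second kind. This contradiction proves the theorem. □

**7.5 Lemma (No Multiplier Relations for $f(z)+c$).**
*In the family $f(z)+c$, relation (11) does not hold for any fixed point $x$ and periodic orbit $O\ne\{x\}$.*

**Proof.** Normalize $f$ to be monic and centered, and write $f=h+az$, where $h$ has no constant or linear term. Use $x$ as parameter, so $c=x-f(x)$. As $x\to\infty$, the points of $O$ are $x_i=\epsilon_ix(1+v_i)$, with $\epsilon_i^d=1$ and $v_i\to0$. They satisfy
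$$f(x_i)-f(x)=x_{i+1}-x .$$
Not all $\epsilon_i$ equal $1$; let $e\ge2$ be the order of the group they generate. Relation (11) would give $\prod_i\epsilon_if'(x_i)/f'(x)=1$.

Suppose $h$ has a term $bz^k$ with $e\nmid k$, and take $k$ maximal. Then $2\le k\le d-2$ and $dv_i=b(1-\epsilon_i^k)x^{k-d}+o(x^{k-d})$. Hence
$$\frac{\epsilon_if'(x_i)}{f'(x)}=1+\frac{d-1-k}{d}\,b\,(1-\epsilon_i^k)\,x^{k-d}+o(x^{k-d}).$$
This is impossible because $\sum(1-\epsilon_i^k)$ has positive real part.

So $h(\epsilon_iz)=h(z)$ for all $i$. Up to errors $O(x^{2-2d})$, we now find
$$v_i=\frac{\epsilon_{i+1}-1-a(\epsilon_i-1)}{h'(x)},\qquad \prod_i\frac{\epsilon_if'(x_i)}{f'(x)}=1+\frac{(1-a)xh''(x)+ah'(x)}{h'(x)^2}\sum_i(\epsilon_i-1).$$
The polynomial $(1-a)xh''+ah'$ must thus be bounded. It vanishes at $0$, so it is zero. Every exponent $k$ of $h$ then satisfies $(1-a)(k-1)+a=0$. This forces $d\ge3$, $h=z^d$ and $a=(d-1)/(d-2)$.

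In this last case, specialize $x$ to a critical point $\omega$. By (11), $O$ becomes superattracting, so a second critical point is periodic. In the coordinate $y=z/\omega$, the map is
$$y\mapsto\frac{(d-1)(dy-y^d)-1}{d(d-2)}.$$
Its other critical points are the $(d-1)$-th roots of unity $\zeta\ne1$, with images $\zeta+(\zeta-1)/(d(d-2))$. At a place above a prime divisor of $d$, these images have absolute value greater than $1$, and every such point escapes. So no second critical point is periodic. □

**Proof of Theorem 3.3.** If $I_n>1$ for infinitely many $n$, we may assume that $n=mq^a$ with $m$ and $q$ fixed and $q\mid I_n$. Use the loops around $c_n$ from the proof of Theorem 3.2. By Lemma 7.5 there are no terms of the second kind, and those of the first kind are divisible by $q$. So $\operatorname{rot}\equiv1\pmod q$, a contradiction. □

**Remark on Exceptional Periods.** The family
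$$p_c(z)=z^6+2cz^3+z+2c^2,\qquad c\in\mathbb C,$$
is regular, with $\bar p=z^6+2z^3+2$, and it is not symmetric. Its fixed points are $(1\pm i)w$ with $2w^3=c$, and both signs give the multiplier $1-12cw^2$. So for $n=2^a$ with $a\ge1$, the terms with $m=1$ in Lemma 7.1 come in equal pairs, and all other terms are even. Since $B=\mathbb C$, conjugates of small loops generate $G_n$. Hence $G_n\ne W_n$ for all these $n$, and the exceptions in Theorem 3.2(3) cannot be removed.

**Remark on Other Families.** Our proof gives no explicit lower bound for the periods it covers, whereas for $z^d+c$ the earlier results cover all periods. It also does not treat families that fail to be regular. These have further obstructions: for the second iterate $(z^2+c)^2+c$, mentioned in [Sch], the polynomial $P_n$ is reducible for every odd $n$. We leave open the description of $G_n$ for arbitrary curves of polynomials.

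## References

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*. Duke Math. J. **59** (1989).

[Bo] T. Bousch, *Sur quelques problèmes de dynamique holomorphe*. Thesis, Université de Paris-Sud (1992).

[BT] X. Buff, Tan Lei, *The quadratic dynatomic curves are smooth and irreducible*. In: Frontiers in Complex Dynamics, Princeton University Press (2014).

[DS] T.-C. Dinh, N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*. Lecture Notes in Math. **1998** (2010).

[DP] J. Doyle, B. Poonen, *Gonality of dynatomic curves and strong uniform boundedness of preperiodic points*. Compos. Math. **156** (2020).

[DF] R. Dujardin, C. Favre, *Distribution of rational maps with a preperiodic critical point*. Amer. J. Math. **130** (2008).

[FR] C. Favre, J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*. Math. Ann. **335** (2006).

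[GO] Y. Gao, Y. Ou, *The dynatomic periodic curves for polynomial $z\mapsto z^d+c$ are smooth and irreducible*. arXiv:1304.4751.

[JX1] Z. Ji, J. Xie, *DAO for curves*. arXiv:2302.02583.

[JX2] Z. Ji, J. Xie, *Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation*. arXiv:2607.12561.

[La] S. Lang, *Division points on curves*. Ann. Mat. Pura Appl. **70** (1965).

[LS] E. Lau, D. Schleicher, *Internal addresses in the Mandelbrot set and irreducibility of polynomials*. Stony Brook Preprint **19** (1994).

[Ly] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*. Ergodic Theory Dynam. Systems **3** (1983).

[MSS] R. Mañé, P. Sad, D. Sullivan, *On the dynamics of rational maps*. Ann. Sci. École Norm. Sup. **16** (1983).

[Mc] C. McMullen, *The Mandelbrot set is universal*. In: The Mandelbrot Set, Theme and Variations, Cambridge University Press (2000).

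[Mi] J. Milnor, *Dynamics in One Complex Variable*. Third edition, Princeton University Press (2006).

[Mo1] P. Morton, *On certain algebraic curves related to polynomial maps*. Compositio Math. **103** (1996).

[Mo2] P. Morton, *Galois groups of periodic points*. J. Algebra **201** (1998).

[Sch] D. Schleicher, *Internal addresses of the Mandelbrot set and Galois groups of polynomials*. arXiv:math/9411238.

[Ta] Tan Lei, *Similarity between the Mandelbrot set and Julia sets*. Comm. Math. Phys. **134** (1990).
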